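\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Decomposable form inequalities]{Sharp bounds for the number of solutions of decomposable form inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stewart bounded the number of integer solutions of $0<|F(\x)|\le m$, independently of the coefficients of $F$, for decomposable forms of essentially finite type. We prove that for degree $d$ and $n$ variables this number is at most $C(n)d^{n-1}m^{n/d}$. The bound is best possible in $d$ and $m$ simultaneously, and it holds for every decomposable form for which the number of solutions has order at most $m^{n/d}$. We also treat forms of infinite volume and give an asymptotic formula whose error term does not involve the height of $F$.
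\end{abstract}

\subjclass[2020]{Primary 11D75, 11J87; Secondary 11D57}
\keywords{decomposable forms, Subspace Theorem}

\maketitle

\section{Introduction}

Let $F$ be a non-zero form of degree $d$ in $n\ge2$ variables with integer coefficients, and suppose that $F$ is decomposable, that is, a product of linear forms over $\CC$. For a positive integer $m$ we write $N_F^*(m)$ for the number of $\x\in\Z^n$ with
\begin{equation}\label{ineq}
0<|F(\x)|\le m,
\end{equation}
and we write $V_F$ for the volume of $\{\x\in\R^n:|F(\x)|\le1\}$. The real solutions of \eqref{ineq} fill a region of volume $V_Fm^{n/d}$. Subscripts on $\ll$ and $\gg$ list the quantities on which the implied constant may depend.

For irreducible binary forms with $d\ge3$, Mahler \cite{M} showed in 1933 that $N_F^*(m)=V_Fm^{2/d}+O_F(m^{1/(d-1)})$. For the same forms Bombieri and Schmidt \cite{BS} obtained $N_F^*(1)\ll d$, and Schmidt \cite[Chapter III, Theorem 1C]{Sch2} obtained
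$$
N_F^*(m)\ll d\,m^{2/d}(1+\log m^{1/d}).
$$
Schmidt \cite{Sch1} conjectured that $N_F^*(m)\ll_{n,d}m^{n/d}$ for non-degenerate norm forms in any number of variables. In 2000 Evertse \cite{E} proved for these forms that
$$
N_F^*(m)\le(16d)^{(n+7)^3/3}\,m^{(n+\sum_{j=2}^{n-1}1/j)/d}(1+\log m)^{n(n-1)/2}.
$$

The form $F$ is of \emph{finite type} if its restriction to every non-zero rational subspace of $\R^n$ has finite volume. In 2001 Thunder \cite[Theorem 2]{Th1} proved that this is so exactly when $|F(\x)|\le m$ has finitely many integer solutions for each $m$. He settled Schmidt's conjecture by showing that in this case
\begin{equation}\label{thunder}
N_F^*(m)\ll_{n,d}m^{n/d}.
\end{equation}

A form of finite type has no non-trivial integer zero. Stewart \cite{St} allowed such zeros. He calls $F$ of \emph{essentially finite type} if its restriction has finite volume on every rational subspace on which $F$ does not vanish identically. Let $d_F$ be the largest number of linear factors of $F$ which vanish at a non-zero integer point; factors are always counted with multiplicity. For forms of essentially finite type with $d>n$, Theorem 1 of \cite{St} states that
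\begin{equation}\label{stewart}
N_F^*(m)\ll_{n,d}m^{\frac1d+\frac{n-1}{d-d_F}}.
\end{equation}
The exponent exceeds $n/d$ as soon as $F$ has a non-trivial integer zero. We shall remove this loss, weaken the hypothesis as far as possible, and determine the dependence on the degree.

\begin{thm}\label{T1}
Let $F$ be a decomposable form of degree $d$ in $n\ge2$ variables with integer coefficients. Suppose that $V_F$ is finite and that $N_F^*(m)$ is finite for every $m$. Then, for every positive integer $m$,
\begin{equation}\label{main}
N_F^*(m)\ll_n d^{\,n-1}m^{n/d}.
\end{equation}
In particular \eqref{main} holds for all forms of essentially finite type.
\end{thm}

Counting points in bounded parts of the region shows that the lower limit of $m^{-n/d}N_F^*(m)$ is at least $V_F$. Both hypotheses are therefore needed even for the estimate $N_F^*(m)\ll_F m^{n/d}$. Theorem \ref{T1} also sharpens \eqref{thunder}, and for $n=2$ it removes the logarithm from Schmidt's bound. Our next result shows that \eqref{main} has the correct order for every $m$ and every $d>2n$.

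\begin{thm}\label{T2}
For all integers $n\ge2$, $d>2n$ and $m\ge1$ there is a decomposable form $F$ of finite type, of degree $d$ in $n$ variables and with integer coefficients, for which $N_F^*(m)\gg_n d^{\,n-1}m^{n/d}$.
\end{thm}

The method applies to forms of infinite volume as well. For a subspace $W$ let $d(W)$ be the number of linear factors of $F$ which do not vanish identically on $W$. Put
$$
\alpha_F=\max_{W}\frac{\dim W}{d(W)},\qquad
\alpha'_F=\max_{W\ne\R^n}\frac{\dim W}{d(W)},
$$
where $W$ runs over the non-zero rational subspaces of $\R^n$. If $V_F$ is finite then $\alpha'_F<\alpha_F=n/d$, see Lemma \ref{hyp}.

\begin{thm}\label{T3}
Suppose only that $N_F^*(m)$ is finite for every $m$. Then
\begin{equation}\label{general}
N_F^*(m)\ll_n(d+\alpha_F\log m)^{n-1}m^{\alpha_F}
\end{equation}
for every $m\ge1$, and $N_F^*(m)\gg_F m^{\alpha_F}$ for all large $m$.
\end{thm}

The form $X_1\cdots X_n$ shows that the power of the logarithm in \eqref{general} cannot be lowered in general. We do not determine the best power for each individual form.

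Thunder \cite{Th1}, \cite{Th2} extended Mahler's asymptotic formula to forms of finite type. For forms of essentially finite type Stewart \cite[Theorem 2]{St} obtained such a formula with error
\begin{equation}\label{sterr}
\ll_{n,d}\mathcal H(F)^{c_F}(\log m)^{n-2}m^{\frac{n-1}{d-a_F}}
+\big(\log(m\mathcal H(F))\big)^{n-1}m^{\frac1d+\frac{n-2}{d-d_F}}.
\end{equation}
Here $\mathcal H(F)$ is the height of $F$, and $a_F$ and $c_F$ are positive numbers defined in \cite{Th1}. Let $l_F$ be the largest multiplicity of a rational linear factor of $F$, with $l_F=0$ if there is none. Then $a_F\ge\max(1,l_F)$.

\begin{thm}\label{T4}
Under the hypotheses of Theorem \ref{T1},
$$
|N_F^*(m)-V_Fm^{n/d}|\ll_n(d+\log m)^{n-1}m^{\alpha'_F}.
$$
If $F$ is of essentially finite type then $\alpha'_F=(n-1)/(d-l_F)$.
\end{thm}

Thus the height and the second power of $m$ disappear from \eqref{sterr}. The first power of $m$ is lowered unless $a_F=l_F$, in which case we have one more logarithm than the first term of \eqref{sterr}. Recall that $F$ has non-zero discriminant if any $n$ of its linear factors are linearly independent.

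\begin{cor}\label{C5}
If $F$ has non-zero discriminant and $d\ge2n-1$ then \eqref{main} holds and
$$
|N_F^*(m)-V_Fm^{n/d}|\ll_n(d+\log m)^{n-1}m^{\frac{n-1}{d-1}}.
$$
\end{cor}

As in \cite{Sch2}, \cite{Th1} and \cite{St}, we estimate products of $n$ factors divided by their determinant, cover the solutions by convex sets and subspaces, and use induction on $n$. To reach $d^{n-1}$ we can afford only $O_n(d)$ subspaces at each step. Lemma \ref{key} provides this on average. It rests on theorems of Evertse and Ferretti \cite{EF} and of Evertse, Schlickewei and Schmidt \cite{ESS} which do not depend on the degree of the ground field. It also uses an average over conjugates in the spirit of \cite{BS}. Integer zeros of $F$ cause no loss because, in contrast with Lemma 6 of \cite{Th1} and of \cite{St}, we bound the irreducible factors of $F$ from below only at the solution itself.

\section{Systems of linear forms}

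From now on implied constants, and the numbers $C_1,C_2,\dots$, depend at most on $n$ unless a subscript says otherwise. Let $\Omega\subset\CC$ be a finite Galois extension of $\Q$ with group $G$, and let $\Ex_\sigma$ denote the mean over $\sigma\in G$. We normalize the absolute values $\|\ \|_v$ of $\Omega$ so that the product formula holds and $\|a\|_v=|\sigma a|^{w_v}$ for an infinite place $v$ induced by $\sigma$, where $w_v$ is the proportion of the elements of $G$ which induce $v$. For a vector or linear form, $\|\ \|_v$ and $\|\ \|$ denote the maximum of $\|\ \|_v$ and of $|\ |$ over the coordinates. The height of a non-zero vector is $h(\y)=\sum_v\log\|\y\|_v$. We put $h^*(\y)=h((1,\y))$, so that $2h^*(a)=\sum_v|\log\|a\|_v|$ for $a\in\Omega^*$.

A \emph{system} on $\R^n$, $n\ge1$, consists of a set $I$ of at most $d$ indices on which $G$ acts, non-zero linear forms $L_i$ over $\Omega$ with no common non-trivial zero, and real numbers $c_i$, such that
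$$
L_{\sigma i}=\sigma L_i,\qquad c_{\sigma i}=c_i\ge\sum_{v\nmid\infty}\log\|L_i\|_v\qquad(i\in I,\ \sigma\in G).
$$
A point $\x\in\R^n$ is \emph{regular} if no $L_i$ vanishes at $\x$. We then put
$$
\ell_i(\x)=\log|L_i(\x)|+c_i,\qquad u_i(\x)=\Ex_\sigma\,\ell_{\sigma i}(\x).
$$
Note that $\ell_{\bar\imath}=\ell_i$, where the bar denotes complex conjugation. For a regular integer point the product formula gives
\begin{equation}\label{upos}
u_i(\x)\ge\sum_{v\nmid\infty}\log\frac{\|L_i\|_v}{\|L_i(\x)\|_v}\ge0,
\end{equation}
each term of the sum being non-negative. The oscillation of a function on a set is the difference between its supremum and its infimum. A set of regular points has \emph{width} at most $R$ if every $\ell_i$ has oscillation at most $R$ on it.

Write $F=b\prod_{i=1}^dL_i$, where the first non-zero coefficient of each $L_i$ is $1$, and let $\Omega$ contain the coefficients. By Gauss's lemma $\sum_i\sum_{v\nmid\infty}\log\|L_i\|_v\le\log|b|$. So if the $L_i$ have no common non-trivial zero, we can choose the $c_i$ so as to obtain a system, the \emph{system of $F$}, with
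\begin{equation}\label{sumu}
\sum_i\ell_i(\x)=\sum_iu_i(\x)=\log|F(\x)|.
\end{equation}

We identify a real subspace with its complexification. For a subspace $W$ let $I(W)$ be the set of $i$ for which $L_i$ does not vanish identically on $W$. Let $W\ne0$ be rational. The forms indexed by $I(W)$, with the same $c_i$, make up a system on $W$ with respect to the lattice $W\cap\Z^n$. If $W\ne\R^n$ is an intersection of kernels of the $L_i$, the other forms make up a system on $\R^n/W$ with respect to the image of $\Z^n$. We normalize volume on $W$ and its cosets so that $W\cap\Z^n$ has covolume $1$.

We shall often use two standard facts about a symmetric convex body $\Pi$ in $W$. For $t\ge1$, a translate of $t\Pi$ contains $\ll t^n$ times as many integer points as $\Pi$. If the integer points of $\Pi$ span $W$, their number is $\ll\vol\Pi$.

A \emph{$W$-basis} is a subset $B$ of $I$ whose forms restrict to a basis of the dual of $W$. For $W=\R^n$ we speak simply of a basis. Let $\Delta_B$ be the determinant of these forms with respect to a fixed basis of $W\cap\Z^n$. For regular $\x$ put
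$$
\pi_B(\x)=\frac{\prod_{i\in B}|L_i(\x)|}{|\Delta_B|},\qquad
\Pi(\x)=\{\y\in\R^n:|L_i(\y)|\le|L_i(\x)|\text{ for all }i\},
$$
and let $N(\x)=|\Pi(\x)\cap\Z^n|$. We have
\begin{equation}\label{basic}
\vol(\Pi(\x)\cap W)\ll\pi_B(\x),\qquad
\Ex_\sigma\log\pi_{\sigma B}(\x)\le\sum_{i\in B}u_i(\x).
\end{equation}
The first inequality holds because any $\dim W$ points of $\Pi(\x)\cap W$ have determinant $\ll\pi_B(\x)$. The second follows from the product formula, since $\|\Delta_B\|_v\le\prod_{i\in B}\|L_i\|_v$ for finite $v$.

For $w\in[0,\infty)^I$ and $s\ge0$ let $W_s(w)$ be the common kernel of the $L_i$ with $w_i\le s$. It is rational if $w$ is $G$-invariant. Run through $I$ in order of increasing $w_i$ and keep each form which is independent on $W$ of its predecessors. This gives a $W$-basis $B$ in which exactly $\dim(W\cap W_s(w))$ elements have $w_i>s$. Hence
\begin{equation}\label{greedy}
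\sum_{i\in B}w_i=\int_0^\infty\dim(W\cap W_s(w))\,ds.
\end{equation}
For $p\in[0,\infty)^I$ put $p(W)=\sum_{i\in I(W)}p_i$ and $\eps(W)=p(W)-\dim W$. Since $w_i>s$ for $i\in I(W_s(w))$,
\begin{equation}\label{layer}
\int_0^\infty p(W_s(w))\,ds\le p\cdot w.
\end{equation}
For a regular integer point $\x$ we write $W_s(\x)$ for $W_s(u(\x))$.

\begin{lem}\label{box}
If $\x$ is a regular integer point and $W$ is a rational subspace then
$$
|\Pi(\x)\cap W\cap\Z^n|\ll\exp\int_0^\infty\dim(W\cap W_s(\x))\,ds.
$$
\end{lem}

\begin{proof}
We may replace $W$ by the span of the points to be counted, and suppose that $W\ne0$. Take $B$ as in \eqref{greedy} with $w=u(\x)$, and apply \eqref{basic} to the conjugate $\sigma B$ for which $\pi_{\sigma B}(\x)$ is least.
\end{proof}

We call $p$ \emph{admissible} if it is $G$-invariant and $\eps(W)\ge0$ for all rational $W$. A \emph{random basis} is a probability distribution on the bases. Its \emph{marginal} is the vector whose $i$-th coordinate is the probability that $i\in B$. The first part of the next lemma is due to Edmonds \cite{Ed}.

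\begin{lem}\label{weights}
If $\eps(W)\ge0$ for all complex subspaces $W$ then there is a random basis with marginal at most $p$. If $p$ is admissible then there is a $G$-invariant random basis with marginal at most $p$, and at most $2^{n+1}$ subspaces $W$ satisfy $\eps(W)\le1/2$.
\end{lem}

\begin{proof}
If no marginal is at most $p$, a separating hyperplane gives $w\ge0$ with $p\cdot w<\min_B\sum_{i\in B}w_i$. The right side is concave and $G$-invariant in $w$, so for admissible $p$ we may replace $w$ by its mean over $G$. In both cases \eqref{greedy} and \eqref{layer} give a contradiction. In the second case we then average the random basis over $G$.

For every basis $B$ the integer $|B\cap I(W)|-\dim W$ is non-negative, and its expectation is at most $\eps(W)$. If it is zero then $W$ is the common kernel of a subset of $B$. This happens with probability at least $1/2$ when $\eps(W)\le1/2$, and $B$ has $2^n$ subsets.
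\end{proof}

Let $S\subset I$. The span of the $L_i$, $i\in S$, has a finest decomposition as a direct sum such that each of these forms lies in a summand. We call the summands the \emph{blocks} of $S$. To find them take a maximal independent subset $B$ of $S$, write
\begin{equation}\label{aij}
L_i=\sum_{j\in B}a_{ij}L_j\qquad(i\in S\setminus B),
\end{equation}
and join $i$ to $j$ when $a_{ij}\ne0$. The blocks are spanned by the connected components of this graph.

Adjoining a form which lies in a block does not change the blocks. Any other form either creates a new block or merges several, so it increases the quantity $2\operatorname{rank}S-(\text{number of blocks})$. This quantity is less than $2n$. Hence $S$ has a subset with fewer than $2n$ elements and the same blocks. We call such a subset a \emph{skeleton} of $S$.

We call a system \emph{non-degenerate} if, for every rational $T$ with $I(T)=I$, each block $U$ of the system on $T$ has no conjugates under $G$ other than $U$ and $\overline U$. This property passes to the systems on such subspaces $T$. The next lemma contains the easy halves of known finiteness criteria, compare \cite{Th1} and \cite{EG}.

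\begin{lem}\label{hyp}
{\rm(i)} If $V_F$ is finite then $n\,d(W)>d\dim W$ for every real subspace $W$ other than $0$ and $\R^n$.

{\rm(ii)} If $N_F^*(m)$ is finite for every $m$, or if $F$ is of essentially finite type, then the system of $F$ is defined and non-degenerate.
\end{lem}

\begin{proof}
(i) Let $k=\dim W$ and let $W'$ be a complement of $W$. Consider the points $\w+\w'$ with $\w\in W$, $\w'\in W'$, $cr^{n-k}/2\le\|\w\|\le cr^{n-k}$ and $\|\w'\|\le cr^{-k}$. For $r=4,4^2,\dots$ they form disjoint sets of equal positive volume on which $|F|\ll_{F,W,W'}c^dr^{n\,d(W)-kd}$. Taking $c$ small we see that the exponent of $r$ must be positive.

(ii) Both hypotheses pass to non-zero restrictions of $F$, so we need only consider $T=\R^n$. The common kernel of the $L_i$ is rational and $F$ is constant on its cosets, so it is $0$ under either hypothesis. Let $U$ be a block.

Suppose that $F$ is of essentially finite type and that there is a block other than $U$ and $\overline U$. The annihilators of $U+\overline U$ and of the sum of the other blocks are complementary real subspaces $W,W'$ with $d(W)+d(W')=d$. This contradicts (i).

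Now suppose that $N_F^*(m)$ is always finite. Let $\K$ be the fixed field of the stabilizer of $U$. If $\K$ is $\Q$ or imaginary quadratic we are done. Otherwise $\K$ has a unit $a$ of infinite order. Define a linear map $g$ by $L\circ g=\sigma(a)L$ for $L\in\sigma U$, and $L\circ g=L$ on the remaining blocks. Then $g$ is rational and its eigenvalues are units, so a power of $g$ lies in $\operatorname{GL}_n(\Z)$. As $|F\circ g|=|F|$, the orbit of a regular integer point under this power is an infinite set on which $|F|$ is constant, a contradiction.
\end{proof}

\section{Two covering lemmas}

\begin{lem}\label{net}
Let $D$ be a positive integer and let $\eta>0$. Suppose that to each element $\xi$ of a finite probability space there is attached a set $Z_\xi\subset\R^D$, defined by a Boolean combination of at most $D$ polynomial inequalities of degree at most $D$. Then one can choose $\ll_{D,\eta}1$ of the sets $Z_\xi$ which cover all the points that lie in $Z_\xi$ with probability at least $\eta$.
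\end{lem}

\begin{proof}
By the bound for sign patterns of polynomials, any $q$ of the sets divide $\R^D$ into $\ll_Dq^D$ classes. So the family of sets $\{\xi:\z\in Z_\xi\}$, $\z\in\R^D$, has Vapnik--Chervonenkis dimension $\ll_D1$. The assertion is now the $\eps$-net theorem of Haussler and Welzl \cite{HW}. See \cite[\S\S6.2, 10.2]{Mat} for both results.
\end{proof}

A convex cone of regular points is \emph{narrow} if every $\ell_i-\ell_j$ has oscillation at most $6$ on it. If $\y$ and $\z$ lie in a narrow cone then
\begin{equation}\label{narrow}
\sum_i\ell_i(\z)\le\sum_i\ell_i(\y)\quad\text{implies}\quad\z\in e^6\Pi(\y).
\end{equation}
A \emph{link} is a triple $(i,j,J)$ with $i,j\in I$ and $J$ an interval. Its size is one more than the length of $J$. Given a set of links and a regular point $\x$, join $i$ and $j$ whenever $\ell_i(\x)-\ell_j(\x)\in J$ for some link $(i,j,J)$. We say that $\x$ is \emph{tied} if any two elements of $I$ are then joined by a path with at most three edges.

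\begin{lem}\label{cones}
If $R\ge d$ and the links have total size at most $R$, then the tied points are covered by $\ll R^{n-1}$ disjoint narrow cones.
\end{lem}

\begin{proof}
Take the real linear forms $\Re L_i$ and $\Im L_i$ for $i\in I$. For each link $(i,j,J)$ and each integer $r$ within distance $2$ of $J-c_i+c_j$ take also the forms
$$
\pm\Re L_i\pm\Im L_i-e^r(\pm\Re L_j\pm\Im L_j).
$$
The signs of these $\ll R$ forms divide $\R^n$ into $\ll R^{n-1}$ convex cones. A cone which contains a tied point $\x$ consists of regular points. Put $|a|_1=|\Re a|+|\Im a|$, so that $|a|\le|a|_1\le\sqrt2|a|$. If a link joins $i$ and $j$ at $\x$ then the integer part of $\log(|L_i|_1/|L_j|_1)$ is constant on the cone. So $\ell_i-\ell_j$ has oscillation at most $1+\log2<2$ there, and the cone is narrow.
\end{proof}

\section{Consequences of the Subspace Theorem}

The first of the two results we quote is a special case of Theorem 2.1 of Evertse and Ferretti \cite{EF}, with $\delta=1/2$.

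\begin{lem}\label{EF}
Let $2\le k\le n$. For each place $v$ of $\Omega$ let $M_{1v},\dots,M_{kv}$ be linear forms in $k$ variables over $\Omega$ with determinant $1$, and let $g_{1v},\dots,g_{kv}$ be real numbers with sum $0$. Suppose that the $g_{jv}$ vanish for almost all $v$, that $\sum_v\max_jg_{jv}\le1$, and that at most $R$ distinct forms occur. Let $\mathcal H$ be the product over $v$ of the largest value of $\|\det\|_v$ on $k$ of the forms which occur. Then there are $\ll(\log3R)^2$ proper subspaces of $\Omega^k$ such that, for each $Q\ge\max(\mathcal H^{1/R},k^2)$, one of them contains all $\y\in\Omega^k$ with
$$
\prod_v\max_j\|M_{jv}(\y)\|_vQ^{-g_{jv}}\le Q^{-1/2}.
$$
\end{lem}

The second is Theorem 2.1 of Evertse, Schlickewei and Schmidt \cite{ESS} for groups of rank at most one.

\begin{lem}\label{ESS}
Let $2\le k\le n$ and let $\Gamma$ be a subgroup of $(\overline\Q^*)^k$ of rank at most $1$. The points $\z$ with $z_1+\dots+z_k=1$ which are coordinatewise products $\mathbf g\w$, where $\mathbf g\in\Gamma$, $\w\in(\overline\Q^*)^k$ and
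$$
h^*(\w)\le k^{-1}\exp(-(4k)^{3k})(1+h^*(\mathbf g)),
$$
lie in $\ll1$ proper linear subspaces of $\overline\Q^k$.
\end{lem}

We first show that approximations of nearly the quality allowed by Liouville's inequality lie in few subspaces, however large the degree is.

\begin{lem}\label{tail}
Let $2\le k\le n$ and let $\K\subset\Omega$ be a field of degree at most $n$. Let $M$ be a non-zero linear form in $k$ variables over $\Omega$ with at most $d$ conjugates over $\K$, and let $\kappa\ge2n^3$. The non-zero $\y\in\K^k$ with
$$
|M(\y)|\le\|M\|\,\|\y\|e^{-\kappa q},\qquad q=1+h(M)+h(\y),
$$
lie in $\ll(1+d/\kappa)^{1/2}$ proper subspaces.
\end{lem}

\begin{proof}
Call the variables $Y_1,\dots,Y_k$. We may suppose that $\|M\|=1$ and that the coefficient of $Y_1$ is $1$. Let $M$ have $D$ conjugates over $\K$, and select $s=\lceil2n^3D/\kappa\rceil\le D$ of them. The $\sigma\in\operatorname{Gal}(\Omega/\K)$ for which $\sigma^{-1}M$ is selected make up a proportion at least $s/(nD)$ of $G$. So the set $\mathcal V$ of infinite places which they induce satisfies
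$$
w:=\sum_{v\in\mathcal V}w_v\ge2n^2/\kappa.
$$
For $v\in\mathcal V$ fix such a $\sigma$. Take the forms $\sigma^{-1}M,Y_2,\dots,Y_k$, with $g_{1v}=-(k-1)w_v/w$ and $g_{jv}=w_v/w$ for $j\ge2$. At the other places take $Y_1,\dots,Y_k$ and $g_{jv}=0$. In Lemma \ref{EF} we may put $R=s+k$, and $\mathcal H\le k!\,e^{sh(M)}$.

Given $\y$, put $Q=e^{2nq}$. Then $Q\ge\max(\mathcal H^{1/R},k^2)$ and $Q^{k/w}\le e^{\kappa q}$. For $v\in\mathcal V$ we have
$$
\|(\sigma^{-1}M)(\y)\|_v=|M(\y)|^{w_v}\le\|\y\|_vQ^{-kw_v/w}.
$$
The product in Lemma \ref{EF} is therefore at most $e^{h(\y)}Q^{-1}\le Q^{-1/2}$. The number of subspaces is $\ll(\log3R)^2\ll s^{1/2}$.
\end{proof}

For a finite set $\cX$ of regular integer points let $\omega(\cX)$ be the largest number of its points in a proper rational subspace.

\begin{lem}\label{key}
Let $S$ be a $G$-stable subset of $I$ and let $\tau\ge1$. Let $\cX$ be a finite set of regular integer points on which $u_i\le\tau$ for all $i\in S$. One can remove $\ll d\,\omega(\cX)$ points from $\cX$ so that, on what remains, $\ell_i-\ell_j$ has oscillation $\ll\tau$ for all $i,j\in I$ such that $L_i$ and $L_j$ lie in the same block of $S$.
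\end{lem}

\begin{proof}
It suffices to treat one block $U$, of dimension $k\ge2$. Since $G$ permutes the blocks, the fixed field $\K$ of the stabilizer of $U$ has degree at most $n$, and $U$ has a basis over $\K$. Evaluation at $\x\in\cX$ defines a $\K$-rational point $[\x]$ of the projective space of the dual of $U$. A hyperplane of this space contains $[\x]$ for at most $\omega(\cX)$ points $\x$.

\emph{Choice of coordinates.} Let $E$ consist of the indices in a skeleton of $S$ whose forms lie in $U$, and let $B\subset E$ give a basis of $U$. With the notation \eqref{aij}, for $i\in E\setminus B$ and $a_{ij}\ne0$, put
$$
z_{ij}(\x)=\frac{a_{ij}L_j(\x)}{L_i(\x)},\qquad H(\x)=1+\max_{i,j}h^*(z_{ij}(\x)).
$$
These pairs $(i,j)$ are the edges of a connected graph on $E$, and $\sum_jz_{ij}(\x)=1$ for each $i$.

Choose $\x_0,\dots,\x_{k-1}\in\cX$ in turn, each with $H$ minimal subject to $[\x_r]$ lying outside the span of its predecessors. If this is impossible then $|\cX|\le\omega(\cX)$ and we are done. Remove the points on the $k$ hyperplanes spanned by $k-1$ of the $[\x_r]$. If any points remain, let $\x_k$ be one with $H$ minimal. Every remaining $\x$ has $H(\x)\ge H(\x_r)$ for $0\le r\le k$.

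Let $Y_1,\dots,Y_k$ be a basis of $U$ over $\K$ in which $[\x_0],\dots,[\x_{k-1}]$ are the coordinate points and $[\x_k]=(1:\dots:1)$. Put $\y=(Y_1(\x),\dots,Y_k(\x))\in\K^k$, and write $L_i=M_i(Y_1,\dots,Y_k)$ whenever $L_i\in U$. We claim that
\begin{equation}\label{heights}
1+h(M_i)+h(\y)\le C_1H(\x)\qquad(i\in E),
\end{equation}
where $C_1\ge1$. To see this, first use the basis $L_j/L_j(\x_0)$, $j\in B$. In that basis $L_i$ is proportional to a coordinate or to the form with coefficients $z_{ij}(\x_0)$, so its height is $\ll H(\x_0)$. The coordinates of any point $[\x']$ are the numbers $L_j(\x')/L_j(\x_0)$. As the graph is connected, their ratios are products of $\ll1$ factors $(z_{ij}(\x')/z_{ij}(\x_0))^{\pm1}$. So $[\x']$ has height $\ll H(\x')+H(\x_0)$. By Cramer's rule the change of basis to $Y_1,\dots,Y_k$ and its inverse are given, up to scalars, by matrices of height $\ll\max_rH(\x_r)$. This proves \eqref{heights}.

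For $i\in E$ and $\sigma\in G$ put
$$
\lambda_{i,\sigma}(\x)=\log\frac{k\|\sigma M_i\|\,\|\sigma\y\|}{|\sigma(M_i(\y))|}\ge0.
$$
The product formula and \eqref{heights} give $\Ex_\sigma\lambda_{i,\sigma}(\x)\le C_2H(\x)$. The stabilizer of $i$ has index at most $d$ in $G$. It preserves $U$, so it fixes $\K$, $\y$ and $M_i$. Hence $\lambda_{i,\sigma}$ is constant on its left cosets, and $\lambda_{i,\sigma}(\x)\le C_2dH(\x)$.

Put $A=4n^3C_1$. Let $\eta\in(0,1)$ be a small number, depending only on $n$, which will be fixed in the second case below. We divide the remaining points into three kinds.

\emph{First case:} $\Ex_\sigma\max(0,\lambda_{i,\sigma}(\x)/H(\x)-A)\ge\eta$ for some $i\in E$. Let $\kappa\ge A$. By \eqref{heights} and Lemma \ref{tail}, applied to $\sigma\K$, $\sigma M_i$ and $\kappa/(2C_1)$, the number of points with $\lambda_{i,\sigma}(\x)\ge\kappa H(\x)$ is $\ll(1+d/\kappa)^{1/2}\omega(\cX)$. There are none if $\kappa>C_2d$. We integrate over $\kappa$, average over $\sigma$ and sum over $i$. The number of points of the first kind is thus
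$$
\ll\eta^{-1}\omega(\cX)\int_0^{C_2d}(1+d/\kappa)^{1/2}\,d\kappa\ll\eta^{-1}d\,\omega(\cX).
$$
We remove them.

\emph{Second case:} $\x$ is not of the first kind and $H(\x)>\tau/\eta$. Put
$$
\psi_\x(i,\sigma)=\big\lfloor\eta^{-1}\min(A,\lambda_{i,\sigma}(\x)/H(\x))\big\rfloor.
$$
As $\sigma$ varies, $\|\sigma\y\|$ depends only on the restriction of $\sigma$ to $\K$. Regard these at most $n$ numbers, the number $e^{\eta H(\x)}$ and the coordinates of $\x$ as real variables, and do the same for a second point $\x'$. The condition $\psi_\x(i,\sigma)\ne\psi_{\x'}(i,\sigma)$ is then of the type in Lemma \ref{net}, with $D\ll_{n,\eta}1$. So there are $\ll_{n,\eta}1$ pairs $(i,\sigma)$ with the following property: if $\psi_\x$ and $\psi_{\x'}$ agree on them, then they differ on a proportion at most $\eta/A$ of $E\times G$.

Put $H_1=H(\x_k)+\tau$, so that $H_1\le2H(\x)$. Classify the points of the second kind by the values of $\psi_\x$ on the chosen pairs and by the integer part of $H_1/(\eta H(\x))$. There are $\ll_{n,\eta}1$ classes. If $\x$ and $\x'$ are in the same class then, since neither is of the first kind,
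\begin{equation}\label{close}
\sum_{i\in E}\Ex_\sigma\left|\frac{\lambda_{i,\sigma}(\x)}{H(\x)}-\frac{\lambda_{i,\sigma}(\x')}{H(\x')}\right|\ll\eta .
\end{equation}

Put $\lambda_{i,v}=w_v\lambda_{i,\sigma}$ if $v$ is infinite and induced by $\sigma$, and $\lambda_{i,v}(\x)=\log(\|L_i\|_v/\|L_i(\x)\|_v)$ if $v$ is finite. Then
$$
\log\|z_{ij}(\x)\|_v=\lambda_{i,v}(\x)-\lambda_{j,v}(\x)+b_{ijv},
$$
where $b_{ijv}$ does not depend on $\x$. By \eqref{upos} the sum of $\lambda_{i,v}(\x)$ over the finite places is at most $\tau$. Taking $\x=\x_k$ we find that $\sum_v|b_{ijv}|\ll H_1$. Together with \eqref{close} this shows that, within a class,
$$
\sum_v\left|\frac{\log\|z_{ij}(\x)\|_v}{H(\x)}-\frac{\log\|z_{ij}(\x')\|_v}{H(\x')}\right|\ll\eta .
$$
Therefore $h^*(z_{ij}(\x)z_{ij}(\x')^{-r})\ll\eta H(\x)$ for any rational $r$ close enough to $H(\x)/H(\x')$ and any choice of the power.

Fix $\x'$ in the class and write $\z_i(\x)=(z_{ij}(\x))_j$. Let $\Gamma_i$ be the division group of the group generated by $\z_i(\x')$. It has rank at most $1$. For each $\x$ in the class there is an $i$ with $h^*(\z_i(\x))\ge H(\x)-1>0$, and then $\z_i(\x)$ has at least two coordinates. We have shown that $\z_i(\x)=\mathbf g\w$ with $\mathbf g\in\Gamma_i$ and $h^*(\w)\le C_3\eta H(\x)$, where $C_3$ is independent of $\eta$. It follows that $1+h^*(\mathbf g)\ge(1-C_3\eta)H(\x)$. We fix $\eta$ so small that Lemma \ref{ESS} applies. A non-trivial linear relation among the coordinates of $\z_i(\x)$ places $[\x]$ on a hyperplane. So there are $\ll\omega(\cX)$ points of the second kind, and we remove them.

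\emph{Third case:} $H(\x)\le\tau/\eta$. Now $h(\y)\le C_4\tau$ by \eqref{heights}. Let $i\in I$ with $L_i\in U$, and consider the points with
\begin{equation}\label{spike}
|M_i(\y)|\le e^{-C_5\tau}\|M_i\|\,\|\y\|.
\end{equation}
Any $k$ such vectors $\y_1,\dots,\y_k$ have determinant of absolute value at most $k!\,e^{-C_5\tau}\prod_r\|\y_r\|$. If it is not zero, the product formula in $\K$ gives $0\le\log k!+kC_4\tau-C_5\tau/n$. This is false for large $C_5$, so the points with \eqref{spike} lie on one hyperplane. We remove them for every $i$, at a cost of at most $d\,\omega(\cX)$ points. On what remains, $\ell_i(\x)-\log\|\y\|$ has oscillation at most $C_5\tau+\log k$ whenever $L_i\in U$. The lemma follows.
\end{proof}

\begin{lem}\label{width}
Suppose that the system is non-degenerate. Let $E$ be a skeleton of $I$, let $\tau\ge1$, and let $\cX$ be a finite set of regular integer points on which $u_j\le\tau$ for all $j\in E$. After the removal of $\ll d\,\omega(\cX)$ points, $\cX$ has width $\ll\tau$.
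\end{lem}

\begin{proof}
Apply Lemma \ref{key} to $S=GE$, which has the same blocks as $I$. Given $i$, choose $j\in E$ in the same block. For each $\sigma$, either $L_{\sigma j}$ or its complex conjugate lies in this block. So $\ell_i-\ell_{\sigma j}$ has oscillation $\ll\tau$, and hence so has $\ell_i-u_j$. Finally $0\le u_j\le\tau$.
\end{proof}

\section{Estimates for the number of integer points}

We begin with the points $\x$ for which $N(\x)$ is small.

\begin{lem}\label{crude}
Let $R\ge d$ and $Y\ge1$. Let $\cX$ be a finite set of regular integer points on which $\sum_iu_i(\x)\le R$ and $N(\x)\le Y$. If $\cX$ has width at most $R$, or if the system is non-degenerate, then $|\cX|\ll R^{n-1}Y$.
\end{lem}

\begin{proof}
The hypotheses pass to the points of $\cX$ in a rational subspace, and $\omega(\cX)=0$ if $n=1$. By induction on $n$ it is enough to prove that
\begin{equation}\label{rec}
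|\cX|\ll d\,\omega(\cX)+R^{n-1}Y.
\end{equation}
By Lemma \ref{width} with $\tau=R$ we may suppose in both cases that $\cX$ has width $\ll R$.

Put $S_0=\emptyset$ and $\cX_0=\cX$. Suppose that exactly $r_k$ indices have their forms outside all the blocks of $S_{k-1}$, with $r_k>0$, and put $\tau_k=2R/r_k$. At each point of $\cX$ at least half of these indices have $u_i\le\tau_k$. So one of them, $i_k$ say, has $u_{i_k}\le\tau_k$ on a subset $\cX_k$ containing at least half of $\cX_{k-1}$. Put $S_k=S_{k-1}\cup Gi_k$. This process stops after $t<2n$ steps, and $|\cX_t|\gg|\cX|$.

The $\tau_k$ increase with $k$, so $u_i\le\tau_k$ on $\cX_t$ for all $i\in S_k$. Apply Lemma \ref{key} to $\cX_t$, $S_k$ and $\tau_k$ for each $k$, and let $\cX'$ be what remains. For each $k$ and each block of $S_k$ choose an index whose form lies in that block. Let $P$ be the set of these $\ll1$ indices. Given $i\in I$, let $k$ be least such that $L_i$ lies in a block of $S_k$, and let $i^*\in P$ be the index chosen for this block. On $\cX'$ the function $\ell_i-\ell_{i^*}$ has oscillation $\ll\tau_k$, and each $k$ arises from at most $r_k$ indices $i$. For $j,j'\in P$ the function $\ell_j-\ell_{j'}$ has oscillation $\ll R$.

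The points of $\cX'$ are therefore tied by links of total size $\ll R+\sum_kr_k\tau_k\ll R$. By Lemma \ref{cones} they lie in $\ll R^{n-1}$ narrow cones. By \eqref{narrow} the points of $\cX'$ in one cone lie in $e^6\Pi(\x)$ for one of them, $\x$, so their number is $\ll Y$. This proves \eqref{rec}.
\end{proof}

Let $W\ne0$ be a rational subspace. A regular integer point $\x$ is \emph{$W$-full} if the integer points of $\Pi(\x)\cap W$ span $W$. Such points can be counted by volume.

\begin{lem}\label{full}
Let $k=\dim W$ and let $\cX$ be a finite set of $W$-full points in one coset of $W$. Let $\mathcal U$ be the union of the sets $\x+\frac14(\Pi(\x)\cap W)$, $\x\in\cX$. Then $|\cX|\ll\vol\mathcal U$.

Suppose further that $\cX$ has width at most $R$, where $R\ge1$, and that $q\cdot u\le\log Y$ on $\cX$, where $q$ is the marginal of a $G$-invariant random $W$-basis. Then $|\cX|\ll R^{k-1}Y$.
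\end{lem}

\begin{proof}
Choose a maximal disjoint family among the given sets. If the sets of $\x$ and $\x'$ meet then $|L_i(\x'-\x)|\le\frac14(|L_i(\x)|+|L_i(\x')|)$ for all $i$, and so $\x'-\x\in\Pi(\x)\cap W$. As $\x$ is $W$-full, there are $\ll\vol(\Pi(\x)\cap W)$ such $\x'$. This gives the first assertion.

On the set attached to $\x$ each $\ell_i$ is within $1$ of $\ell_i(\x)$. So $\mathcal U$ has width at most $R+2$. By \eqref{basic} the expectation over $B$ of $\log\pi_B(\y)$ is at most $\log Y+k$ for $\y\in\mathcal U$. Hence
$$
1\le\Ex_B\max\big(0,\log(e^{k+1}Y/\pi_B(\y))\big),
$$
and on integrating over $\mathcal U$ we obtain
$$
\vol\mathcal U\le\Ex_B\int_0^\infty\vol\{\y\in\mathcal U:\pi_B(\y)\le e^{k+1-s}Y\}\,ds.
$$
Divide the set under the integral into $\ll R^{k-1}$ parts according to the integer parts of $k-1$ of the $\ell_j$, $j\in B$. On each part $|L_j(\y)|\le t_j$ for $j\in B$, where $\prod_jt_j\ll e^{-s}Y|\Delta_B|$. So each part has volume $\ll e^{-s}Y$, and the second assertion follows.
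\end{proof}

Let $p$ be admissible, and let $\mathcal W$ be the set of non-zero rational subspaces $W$ with $\eps(W)\le1/2$. By Lemma \ref{weights}, $|\mathcal W|\ll1$. Let $W\in\mathcal W$ and $\eps=\eps(W)$. The common kernel of the forms outside $I(W)$ has dimension at most $p(W)<\dim W+1$, so it is $W$. Applying Lemma \ref{weights} on $W$, fix a $G$-invariant random $W$-basis with marginal $q\le p$, and put
$$
p^W_i=\begin{cases}q_i&\text{if }i\in I(W),\\ p_i/(1-\eps)&\text{otherwise.}\end{cases}
$$
For rational $W'\supsetneq W$ we have
$$
p(W')-p(W)\ge\dim(W'/W)-\eps\ge(1-\eps)\dim(W'/W).
$$
So the part of $p^W$ outside $I(W)$ is admissible on $\R^n/W$. Also $q$ is admissible on $W$. On considering $T\cap W$ and $(T+W)/W$ for a rational subspace $T$, we see that $p^W$ is admissible on $\R^n$.

Put $\theta=(4n+4)^{-n-1}$.

\begin{lem}\label{split}
Let $\x$ be a regular integer point with $p\cdot u(\x)\le\log X$. Then either $N(\x)\ll X^{1-\theta}$, or there is a $W\in\mathcal W$ such that $\x$ is $W$-full and
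\begin{equation}\label{gain}
p^W\cdot u(\x)\le(1-\theta\eps(W))\log X.
\end{equation}
\end{lem}

\begin{proof}
Write $u=u(\x)$, $W_r=W_r(\x)$ and $\rho=\int_0^\infty\dim W_r\,dr$. By Lemma \ref{box} we may suppose that $\rho>(1-\theta)\log X$. Then, by \eqref{layer}, $X>1$ and
\begin{equation}\label{defect}
\int_0^\infty\eps(W_r)\,dr<\theta\log X.
\end{equation}
Put $\kappa=4n+4$ and $s_j=\kappa^j\theta\log X$ for $0\le j\le n$. Since $ns_n<\frac14\log X<\rho$, the space $W_{s_n}$ is not zero. So two consecutive members of the chain $W_{s_0}\supset\dots\supset W_{s_n}$ coincide. That is, there is an $s\ge\theta\log X$ with $W_s=W_{\kappa s}\ne0$. Call this space $W$ and put $\eps=\eps(W)$. By \eqref{defect}, $W\in\mathcal W$.

For $i\in I(W)$ we have $u_i>\kappa s$. Also
$$
\sum_{i\in I(W)}p_iu_i\ge\int_s^\infty p(W_r)\,dr\ge\rho-ns,
$$
so the sum of $p_iu_i$ over the other indices is at most $\theta\log X+ns\le(n+1)s$. In passing from $p$ to $p^W$ we lower the weights on $I(W)$ by a total of $\eps$ and multiply the others by at most $1+2\eps$. Thus
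$$
p^W\cdot u\le\log X-\eps\kappa s+2\eps(n+1)s\le\log X-\eps s,
$$
which gives \eqref{gain}.

Suppose finally that the integer points of $\Pi(\x)\cap W$ span a space $T\ne W$. By Lemma \ref{box}, each coset of $W$ contains $\ll\exp\int_0^\infty\dim(T\cap W_r)\,dr$ integer points of $\Pi(\x)$. By the same lemma on $\R^n/W$, the number of cosets which contain such points is $\ll\exp\int_0^s\dim(W_r/W)\,dr$. The sum of the two integrals is at most $\rho-s$. So $N(\x)\ll X^{1-\theta}$.
\end{proof}

\begin{lem}\label{window}
Let $p$ be admissible with $p_i\ge1/d$ for all $i$. Let $X\ge1$ and $R\ge d+\log X$. If $\cX$ is a finite set of regular integer points of width at most $R$ on which $p\cdot u\le\log X$, then $|\cX|\ll R^{n-1}X$.
\end{lem}

\begin{proof}
We use induction on $n$. On $\cX$ we have $\sum_iu_i\le d\log X$. By Lemma \ref{crude}, with $R(1+\log X)$ in place of $R$, the number of points which satisfy the first alternative of Lemma \ref{split} is
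$$
\ll R^{n-1}(1+\log X)^{n-1}X^{1-\theta}\ll R^{n-1}X.
$$
It remains to count, for a given $W\in\mathcal W$, the $W$-full points with $p^W\cdot u\le\log X$. If $W=\R^n$ then Lemma \ref{full} suffices.

Otherwise let $k=\dim W$. For an integer $j$ with $1\le j\le1+\log X$ consider the points with
$$
j-1\le\sum_{i\notin I(W)}p^W_iu_i<j.
$$
By the inductive hypothesis on $\R^n/W$ they lie in $\ll R^{n-k-1}e^j$ cosets of $W$. By Lemma \ref{full} each coset contains $\ll R^{k-1}Xe^{-j}$ of them. There are at most $R$ values of $j$, and the result follows.
\end{proof}

\begin{lem}\label{count}
Suppose that the system is non-degenerate. Let $p$ be admissible with $p_i\ge1/d$ for all $i$, and let $X\ge1$. The number of regular integer points with $p\cdot u\le\log X$ is $\ll(d+\log X)^{n-1}X$.
\end{lem}

\begin{proof}
Again we use induction on $n$. Let $\cX$ be any finite set of such points, let $E$ be a skeleton of $I$, and put $R=2(d+\log X)$ and $\tau(\x)=\max_{i\in E}u_i(\x)$. By the inductive hypothesis $\omega(\cX)\ll R^{n-2}X$. So Lemmas \ref{width} and \ref{window} show that $\ll R^{n-1}X$ points have $\tau(\x)\le R$.

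For $j\ge1$ and $i\in E$ let $\cX_{ij}$ be the set of points with $2^{j-1}R<u_i(\x)=\tau(\x)\le2^jR$. Let $\nu$ be the uniform probability vector on the orbit $Gi$, and put
$$
p'=\Big(1+\frac1d\Big)\Big(p-\frac{\nu}{2d}\Big).
$$
All the coordinates of $p'$ are at least $1/(2d)$. It is admissible because $(1+1/d)(k-1/(2d))\ge k$ for $k\ge1$. On $\cX_{ij}$ we have
$$
p'\cdot u\le\log X+\frac{\log X}{d}-\frac{2^{j-1}R}{2d}\le\log X-2^{j-1}.
$$
Put $X_j=X\exp(-2^{j-1})$. If $X_j<1$ then $\cX_{ij}$ is empty. Otherwise we repeat the argument of the first paragraph with $p'$, $2d$, $X_j$ and $2^jR$ in place of $p$, $d$, $X$ and $R$. This gives $|\cX_{ij}|\ll(2^jR)^{n-1}X_j$, and the sum over $i$ and $j$ is $\ll R^{n-1}X$.
\end{proof}

\section{Estimates for the volume}

In this section $V_F$ is finite, we work with the system of $F$, and $p_i=n/d$ for all $i$. For a regular real point $\x$ and a basis $B$ put
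$$
\pi(\x)=\min_B\pi_B(\x),\qquad
\gamma(\x)=\log\frac{|F(\x)|^{n/d}}{\pi(\x)},\qquad
\gamma_B(\x)=\log\frac{\pi_B(\x)}{\pi(\x)}.
$$
The functions $\gamma$ and $\gamma_B$ are unchanged when $\x$ is scaled. By \eqref{sumu} and \eqref{basic}, any $G$-invariant random basis with marginal $p$ satisfies
\begin{equation}\label{gam}
0\le\Ex_B\gamma_B(\x)\le\gamma(\x).
\end{equation}
Such a random basis exists by Lemmas \ref{weights} and \ref{hyp}, since the coordinates of $p$ and those of any marginal have the same sum $n$.

\begin{lem}\label{volume}
For $t\ge1$ the regular points with $\gamma(\x)\le t$ are covered by $\ll(dt)^{n-1}$ disjoint narrow cones. For $t\ge0$,
\begin{equation}\label{voltail}
\vol\{\x:0<|F(\x)|\le1,\ \gamma(\x)\ge t\}\ll d^{\,n-1}(1+t)^{n-1}e^{-t}.
\end{equation}
In particular $V_F\ll d^{\,n-1}$.
\end{lem}

\begin{proof}
For complex subspaces $W,W'$ we have
$$
\eps(W+W')+\eps(W\cap W')\le\eps(W)+\eps(W').
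$$
Take $W'=\overline W$ and use Lemma \ref{hyp}. We find that $\eps(W)\ge0$ always. Call $W$ critical if $\eps(W)=0$ and $W\ne0,\CC^n$. Then $W\oplus\overline W=\CC^n$, so $\dim W=n/2$ and $|I(W)|=d/2$. If $W'$ is another critical subspace then $\eps(W+W')=0$, so $W+W'=\CC^n$ and $I(W')=I\setminus I(W)$. Thus if critical subspaces exist, their sets $I(W)$ divide $I$ into two halves which are interchanged by complex conjugation. The group $G$ preserves this partition, since a critical subspace is an intersection of kernels of the $L_i$.

Let $\mathcal P$ be the set of pairs $(i,j)$ in the same half, or the set of all pairs if there is no critical subspace. For $(i,j)\in\mathcal P$ add $1/d$ to $p_i$ and subtract $1/d$ from $p_j$. Since $d\eps(W)$ is an integer, the new vector satisfies the first hypothesis of Lemma \ref{weights}. So it is the marginal of a random basis $\beta_{ij}$. Replacing $\beta_{ij}$ by the mean over $\sigma$ of $\sigma^{-1}\beta_{\sigma i,\sigma j}$, we may suppose that $\sigma\beta_{ij}=\beta_{\sigma i,\sigma j}$. The mean $\beta$ of the $\beta_{ij}$ over $\mathcal P$ is then $G$-invariant with marginal $p$.

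Fix $\x_0$ with $\gamma(\x_0)\le t$, if there is one. Let $\gamma(\x)\le t$ and put $\phi_i=\ell_i(\x)-\ell_i(\x_0)$. The sum $\sum_{i\in B}\phi_i$ differs from $\gamma_B(\x)-\gamma_B(\x_0)$ by a number independent of $B$. Comparing its expectations under $\beta_{ij}$ and $\beta_{ji}$ gives
$$
\frac2d|\phi_i-\phi_j|\le(\Ex_{\beta_{ij}}+\Ex_{\beta_{ji}})\big(\gamma_B(\x)+\gamma_B(\x_0)\big).
$$
By \eqref{gam} the mean of $|\phi_i-\phi_j|$ over $\mathcal P$ is at most $2dt$. Since $\phi_{\bar\jmath}=\phi_j$, and one of $(i,j)$, $(i,\bar\jmath)$ always lies in $\mathcal P$, the mean over all pairs is at most $4dt$. Let $\phi$ be the mean of the $\phi_i$. Then $\Ex_\beta\sum_{j\in B}|\phi_j-\phi|\le4ndt$. By Markov's inequality, with $\beta$-probability at least $1/2$,
\begin{equation}\label{goodB}
\gamma_B(\x)\le4t\quad\text{and}\quad|\phi_j-\phi|\le16ndt\ \text{ for all }j\in B.
\end{equation}
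These conditions amount to polynomial inequalities of degree $\ll1$ in $\x$ and the two further variables $\pi(\x)$ and $e^\phi$. By Lemma \ref{net} there is a collection of $\ll1$ bases such that every $\x$ with $\gamma(\x)\le t$ satisfies \eqref{goodB} for one of them.

Suppose that \eqref{goodB} holds. For $j,j'\in B$ it confines $\ell_j(\x)-\ell_{j'}(\x)$ to a fixed interval of length $64ndt$. For $i\notin B$ choose $j\in B$ with $|a_{ij}L_j(\x)|$ maximal in \eqref{aij}, and let $B'$ be the basis obtained by exchanging $j$ for $i$. Then
$$
e^{-4t}\le\frac{\pi_{B'}(\x)}{\pi_B(\x)}=\frac{|L_i(\x)|}{|a_{ij}L_j(\x)|}\le n.
$$
So all points with $\gamma\le t$ are tied by $\ll1$ links of size $\ll dt$ and $\ll d$ links of size $\ll t$. Lemma \ref{cones} gives the first assertion.

Let $r\ge0$, and take a narrow cone containing a point $\y$ with $r\le\gamma(\y)\le r+1$, scaled so that $|F(\y)|=1$. By \eqref{narrow} and \eqref{basic}, the part of the cone where $|F|\le1$ has volume $\ll\pi(\y)\le e^{-r}$. There are $\ll(d(r+1))^{n-1}$ cones to consider. Summing over $r=t,t+1,\dots$ gives \eqref{voltail}.
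\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T3}}

Suppose that the system of $F$ is non-degenerate. The vector with all coordinates equal to $\alpha_F$ is admissible, and $\alpha_F\ge n/d$. So Lemma \ref{count} with $X=m^{\alpha_F}$, together with \eqref{sumu}, gives \eqref{general}. By Lemma \ref{hyp} this proves the upper bound in Theorem \ref{T3}. It also shows that $N_F^*(m)$ is finite for every form whose system is non-degenerate, and in particular for every form of essentially finite type.

For the lower bound let $W$ attain the maximum which defines $\alpha_F$, and fix $\x_0\in\Z^n$ with $F(\x_0)\ne0$. Then $F(\x_0+\w)$ is a non-zero polynomial of degree $d(W)$ in $\w\in W$. For small $c>0$ and large $m$, the integer points $\w\in W$ with $\|\w\|\le cm^{1/d(W)}$ therefore yield $\gg_Fm^{\alpha_F}$ solutions. This proves Theorem \ref{T3}.

We turn to Theorem \ref{T1}. Put $p_i=n/d$ and $X=m^{n/d}$. By Lemma \ref{hyp} the system of $F$ is non-degenerate, $p$ is admissible, and $\eps(W)\ge1/d$ for all rational $W\ne0,\R^n$. The solutions of \eqref{ineq} are the regular integer points with $p\cdot u\le\log X$. We divide them according to Lemma \ref{split}.

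By Lemma \ref{crude} with $R=d+\log m$, the number of solutions with $N(\x)\ll X^{1-\theta}$ is
$$
\ll d^{\,n-1}(1+\log X)^{n-1}X^{1-\theta}\ll d^{\,n-1}X.
$$

Next consider the $\R^n$-full solutions. On the set $\mathcal U$ of Lemma \ref{full} we have $|F|\le(5/4)^dm$. So their number is $\ll V_FX$, which is $\ll d^{\,n-1}X$ by Lemma \ref{volume}.

Every other solution satisfies \eqref{gain} for one of $\ll1$ subspaces $W\ne0,\R^n$. The vector $p'=(p+p^W)/2$ is admissible, its coordinates are at least $1/d$, and
$$
p'\cdot u(\x)\le\Big(1-\frac{\theta}{2d}\Big)\log X.
$$
Put $t=(\log X)/d$. By Lemma \ref{count} the number of these solutions is
$$
\ll d^{\,n-1}(1+t)^{n-1}e^{-\theta t/2}X\ll d^{\,n-1}X.
$$
This completes the proof of Theorem \ref{T1}.

\section{Proof of Theorem \ref{T2}}

We first observe that a form with non-zero discriminant and $d\ge2n-1$ has a non-degenerate system. Indeed, suppose that on some subspace there were two or more blocks. The forms in one block would have a common non-trivial zero, and so would the remaining forms. This would give $d\le2(n-1)$.

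If $F$ has a non-degenerate system and no non-trivial integer zero, then $|F(\x)|\le m$ has finitely many integer solutions for each $m$. So $F$ is of finite type, by the theorem of Thunder quoted in Section 1. We use two such forms.

Let $\vartheta$ be a root of $(t-1)(t-2)\cdots(t-d)-1$. This polynomial is irreducible, by a classical observation of Schur. Let $F_1$ be the norm from $\Q(\vartheta)$ to $\Q$ of $X_1+\vartheta X_2+\dots+\vartheta^{n-1}X_n$. Its discriminant is non-zero, so it is of finite type. The numbers $\vartheta-1,\dots,\vartheta-d$ are units. Their products $n-1$ at a time give
\begin{equation}\label{ex1}
N_{F_1}^*(1)\ge\binom{d+n-2}{n-1}\gg d^{\,n-1}.
\end{equation}

Next fix a totally real field $\K$ of degree $n$, depending only on $n$, with no subfields other than $\Q$ and $\K$. Let $P$ be its norm form with respect to an integral basis. Write $d=kn+r$ with $k\ge1$ and $n<r\le2n$. Let $P'$ be the norm of $X_1+\zeta X_2+\dots+\zeta^{n-1}X_n$, where $\zeta=2^{1/r}$, and put $F_2=P^kP'$.

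On $\R^n$ the factors of $P'$ give a single block. The Galois group acts primitively on the $n$ factors of $P$, so on a non-zero rational subspace they give either one block or $n$ blocks. On a proper subspace the second case is impossible. Hence the system of $F_2$ is non-degenerate and $F_2$ is of finite type.

For $Z\ge1$ the field $\K$ has $\gg Z$ principal ideals of norm at most $Z$, and each has a generator whose conjugates are $\ll Z^{1/n}$ in absolute value. It has $\gg d^{n-1}$ units whose conjugates are at most $e^d$ in absolute value. The products of these generators and units give $\gg d^{n-1}Z$ distinct integer points. Since $r\le2n$, at each of them
$$
0<|F_2(\x)|\le Z^k(C_6e^dZ^{1/n})^r\le(C_7Z)^{d/n}.
$$
If $m^{n/d}\ge C_7$ we take $F=F_2$ and $Z=m^{n/d}/C_7$. Otherwise we take $F=F_1$ and use \eqref{ex1}.

\section{Proof of Theorem \ref{T4}}

Put $\alpha=\alpha'_F$, $X=m^{n/d}$ and $R=d+\log m$. Recall that $d\alpha<n$. If $\x$ is a regular integer point and $W$ is a proper rational subspace, then $\dim(W\cap W_s(\x))\le\alpha|I(W_s(\x))|$. So Lemma \ref{box}, \eqref{sumu} and \eqref{layer} give
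\begin{equation}\label{proper}
|\Pi(\x)\cap W\cap\Z^n|\ll|F(\x)|^\alpha.
\end{equation}

Let $\y$ be a regular real point, and let $\mu_1\le\dots\le\mu_n$ be the successive minima of $\Pi(\y)$. We claim that
\begin{equation}\label{minima}
\min(1,\mu_n)\vol\Pi(\y)\ll|F(\y)|^\alpha.
\end{equation}
If $\mu_n\le1/n$ there is an integer point $\x$ in $\y+\frac12\Pi(\y)$. Then $\Pi(\y)\subset2\Pi(\x)$ and $0<|F(\x)|\le2^d|F(\y)|$. The hyperplane spanned by the first $n-1$ minimal vectors contains $\gg(\mu_1\cdots\mu_{n-1})^{-1}$ integer points of $\Pi(\y)$. By Minkowski's second theorem this is $\gg\mu_n\vol\Pi(\y)$, and \eqref{minima} follows from \eqref{proper}. If $\mu_n>1/n$ we apply the case just proved to $n\mu_n\y$ and use $d\alpha<n$.

Take the cones of Lemma \ref{volume} with $t=1+\log(n!X)$. There are $\ll R^{n-1}$ of them. By \eqref{voltail} the real solutions of \eqref{ineq} outside these cones have volume $\ll R^{n-1}$. An integer solution $\x$ outside them has $\pi(\x)<1/n!$. So the integer points of $\Pi(\x)$ lie in a proper subspace, and $N(\x)\ll m^\alpha$ by \eqref{proper}. By Lemma \ref{crude} there are $\ll R^{n-1}m^\alpha$ such solutions. It remains to show that, for each narrow cone $\cK$, the set $\mathcal D=\{\z\in\cK:|F(\z)|\le m\}$ satisfies
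\begin{equation}\label{disc}
\big|\,|\mathcal D\cap\Z^n|-\vol\mathcal D\,\big|\ll m^\alpha.
\end{equation}
Choose $\y\in\cK$ with $|F(\y)|=m$. Put $\Pi=\Pi(\y)$ and let $\mu$ be its last minimum. By \eqref{narrow}, $\mathcal D\subset e^6\Pi$.

Suppose that $\mu>1$. Then $\vol\mathcal D\ll m^\alpha$ by \eqref{minima}. If $\mathcal D$ has integer points, let $\x$ be one with $|F(\x)|$ maximal. They all lie in $e^6\Pi(\x)$, so their number is $\ll|e^{-6}\Pi(\x)\cap\Z^n|$. Since $e^{-6}\Pi(\x)\subset\Pi$, the points counted here lie in a proper subspace. Now \eqref{proper} gives \eqref{disc}.

Suppose that $\mu\le1$. Measure distances in the norm with unit ball $\Pi$, and tile $\R^n$ by fundamental parallelepipeds of $\Z^n$ of diameter $\ll\mu$. The left side of \eqref{disc} is at most the total volume of the tiles which meet both $\mathcal D$ and its complement. Those which are not contained in $\cK$ meet the boundary of the convex set $\cK\cap e^6\Pi$, so their total volume is $\ll\mu\vol\Pi$.

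To treat the others put $f=|F|^{1/d}$. For $\z\in\cK$ we have $|L_i(\z)|\ge e^{-6}|L_i(\y)|f(\z)m^{-1/d}$. So the derivative of $f$ at $\z$ along a vector $\w\in\Pi$ has absolute value at most
$$
f(\z)\max_i|L_i(\w)/L_i(\z)|\le e^6m^{1/d}.
$$
Hence $f=m^{1/d}(1+O(\mu))$ on the tiles in question. By homogeneity their total volume is $\ll\mu\vol\mathcal D\ll\mu\vol\Pi$. Now \eqref{disc} follows from \eqref{minima}.

Finally let $F$ be of essentially finite type. The largest value of $\dim W/d(W)$ on rational hyperplanes is $(n-1)/(d-l_F)$. A non-zero rational subspace $W$ of smaller dimension lies in a rational hyperplane on which $F$ does not vanish identically. Lemma \ref{hyp}, applied on that hyperplane, gives $\dim W/d(W)<(n-1)/d$. So $\alpha'_F=(n-1)/(d-l_F)$, and Theorem \ref{T4} is proved.

For Corollary \ref{C5}, the system of $F$ is non-degenerate by the observation at the start of Section 8, and $V_F$ is finite by \cite{BT}. So Theorems \ref{T1} and \ref{T4} apply. Since $d(W)\ge d-n+\dim W$ for $W\ne0$, we have $\alpha'_F\le(n-1)/(d-1)$.

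\begin{thebibliography}{99}

\bibitem{BT} M.A.~Bean and J.L.~Thunder, Isoperimetric inequalities for volumes associated with decomposable forms, {\em J. London Math. Soc.} {\bf 54} (1996), 39--49.

\bibitem{BS} E.~Bombieri and W.M.~Schmidt, On Thue's equation, {\em Invent. Math.} {\bf 88} (1987), 69--81.

\bibitem{Ed} J.~Edmonds, Matroids and the greedy algorithm, {\em Math. Programming} {\bf 1} (1971), 127--136.

\bibitem{E} J.-H.~Evertse, On the norm form inequality $|F(\x)|\le h$, {\em Publ. Math. Debrecen} {\bf 56} (2000), 337--374.

\bibitem{EF} J.-H.~Evertse and R.G.~Ferretti, A further improvement of the Quantitative Subspace Theorem, {\em Annals of Math.} {\bf 177} (2013), 513--590.

\bibitem{EG} J.-H.~Evertse and K.~Gy\H{o}ry, Finiteness criteria for decomposable form equations, {\em Acta Arith.} {\bf 50} (1988), 357--379.

\bibitem{ESS} J.-H.~Evertse, H.P.~Schlickewei and W.M.~Schmidt, Linear equations in variables which lie in a multiplicative group, {\em Annals of Math.} {\bf 155} (2002), 807--836.

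\bibitem{HW} D.~Haussler and E.~Welzl, $\eps$-nets and simplex range queries, {\em Discrete Comput. Geom.} {\bf 2} (1987), 127--151.

\bibitem{M} K.~Mahler, Zur Approximation algebraischer Zahlen III, {\em Acta Math.} {\bf 62} (1933), 91--166.

\bibitem{Mat} J.~Matou\v{s}ek, \textit{Lectures on Discrete Geometry}, Graduate Texts in Mathematics {\bf 212}, Springer, New York, 2002.

\bibitem{Sch1} W.M.~Schmidt, The number of solutions of norm form equations, {\em Trans. Amer. Math. Soc.} {\bf 317} (1990), 197--227.

\bibitem{Sch2} W.M.~Schmidt, \textit{Diophantine Approximations and Diophantine Equations}, Lecture Notes in Mathematics {\bf 1467}, Springer, Berlin, 1991.

\bibitem{St} C.L.~Stewart, On the number of solutions of decomposable form inequalities, arXiv:2410.01097 (2024).

\bibitem{Th1} J.L.~Thunder, Decomposable form inequalities, {\em Annals of Math.} {\bf 153} (2001), 767--804.

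\bibitem{Th2} J.L.~Thunder, Asymptotic estimates for the number of integer solutions to decomposable form inequalities, {\em Compositio Math.} {\bf 141} (2005), 271--292.

\end{thebibliography}

\end{document}
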